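\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
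\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Minimal index and hyperfinite subfactors\\ without multi-matrix models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every odd prime $k$ we construct an irreducible subfactor of the hyperfinite $\II_1$ factor, with index $2k^2$, whose index cannot be recovered from multi-matrix inclusions and automorphisms. Whenever its standard invariant is represented on a locally trivial inclusion, for instance on type I algebras with arbitrary centers, the minimal index drops to exactly $8(k-1)$. In particular, all graphs on which the invariant acts have the same norm as the principal graph, although the invariant is not amenable. Moreover, no subfactor with this standard invariant is a limit of finite-dimensional commuting squares, periodic or not.
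\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The index of a subfactor has been tied to norms of graphs since its definition by Jones \cite{Jon83}. The index of a connected inclusion of multi-matrix algebras is the squared norm of the inclusion matrix, and this accounts for the discrete series of values below 4, see \cite{GdHJ89}. Giorgetti and Longo \cite{GiLo19} extended this formula to all inclusions with finite-dimensional centers, and to rigid 2-$C^*$-categories in the sense of \cite{LoRo97}. There the minimal index is the squared norm of a matrix dimension, and minimality is detected by a spherical state.

They also raised the question of realizing abstract 2-$C^*$-categories by bimodules. Free product methods answer it for finite-dimensional centers \cite{GiYu23}, as they did for standard invariants \cite{Pop95}. The much harder question, recalled in \cite{GiYu23}, is which categories can be realized on the hyperfinite $\II_1$ factor $R$. It contains Jones' problem on the indices of irreducible subfactors of $R$.

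There are two main sources of such realizations. One consists of limits of multi-matrix inclusions. It covers amenable categories \cite{Pop94}, \cite{HaYa00}, commuting squares on finite or infinite graphs \cite{Sch90}, \cite{Bis94}, and the recent examples in \cite{Kit26}. The other consists of groups of automorphisms, possibly with a 3-cocycle \cite{Jon79}, \cite{BiHa96}. Multi-matrix inclusions and the diagonal inclusions defined by automorphisms are both \emph{locally trivial}: as bimodules, they are sums of isomorphisms between corners. It is therefore natural to ask whether the standard invariant of an irreducible hyperfinite subfactor can always be represented on a locally trivial inclusion with the same minimal index.

A principle of this kind, for atomic algebras, is behind Popa's program to show that the indices of irreducible subfactors of $R$ are squared norms of graphs \cite{Pop23}. The Temperley--Lieb--Jones invariant with index in $(4,4.026)$ acts only on graphs of norm 2, and this is the evidence that it does not occur in $R$. Hyperfinite standard invariants which do not come from a single finite-dimensional commuting square are known, see \cite{Bis94}, \cite{NiPo26}, and \cite{BiNi26} for arithmetic obstructions. However, the example of \cite{Bis94} and the amenable ones of \cite{NiPo26} do act on infinite graphs of the right norm.

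The aim of this paper is to show that the principle is false. There is an irreducible subfactor of $R$ with index 18 such that every locally trivial representation of its standard invariant has minimal index 16. More generally, the same happens with $2k^2$ and $8(k-1)$ for every odd prime $k$ (Theorem \ref{thm:main}), so the ratio can be arbitrarily small. Furthermore, no subfactor with one of these invariants can be approximated by commuting squares of finite-dimensional, or even locally trivial, inclusions (Theorem \ref{thm:approx}). Thus these invariants behave on graphs just as the Temperley--Lieb--Jones invariants in the conjectural gap do, and yet they occur in $R$.

The starting point is that an inclusion of index 2 has two multi-matrix models, $\mathbb{C}\subset\mathbb{C}^2$ and $\mathbb{C}^2\subset M_2(\mathbb{C})$, while $R$ has only one subfactor of index 2. We attach to the smaller algebra a finite symmetry whose Connes obstruction allows the first model on at most a fraction $1/k$ of the center. We attach to the larger algebra one which does the same for the second model. In a locally trivial inclusion the two requirements are in conflict. On $R$ they can be imposed together, by Ocneanu's uniqueness theorem \cite{Ocn85}.

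In Section \ref{sec:rep} we state the results. In Section \ref{sec:lt} we collect some facts on locally trivial inclusions. In Section \ref{sec:tower} we isolate the relations which cause the conflict, and bound the minimal index from above. The subfactors are constructed in Section \ref{sec:tori} from noncommutative tori. In Section \ref{sec:graph} we compute the norm of the principal graph, which gives the lower bound. In Section \ref{sec:approx} we treat approximation by commuting squares.

Several ingredients have precedents. Compositions of group-type subfactors were introduced in \cite{BiHa96}, and Connes' obstruction appears in the index 4 compositions of \cite{IzKa93}. Lemma \ref{lem:anomaly} is the operator-algebraic form of the fact that a 3-cocycle must vanish on stabilizers in a module category \cite{Ost03}. The split quadratic form of Section \ref{sec:tori} is the one which governs Morita equivalence of noncommutative tori \cite{RiSc99}, see also \cite{EvJo24} for their categorical symmetries.

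We do not settle Jones' problem, nor the realization problem for all categories. The indices of our subfactors are integers. What the examples show is that a solution of the realization problem cannot use multi-matrix approximations and automorphisms alone, and that a proof of the gap must use more about the Temperley--Lieb--Jones invariant than the absence of graphs of the right norm.

\section{Representations of the standard invariant and minimal index}\label{sec:rep}

All von Neumann algebras are non-zero and $\sigma$-finite, inclusions are unital, and $k$ is an odd prime. As in \cite{GiLo19}, the \textbf{minimal index} of $\cN\subset\cM$ is
$$[\cM:\cN]_0=\inf_E\|\Ind(E)\|,$$
where $E$ runs over the normal faithful conditional expectations onto $\cN$. If $x=\sum_m mE(m^*x)$ for all $x\in\cM$, then $\Ind(E)=\sum_m mm^*\in\cZ(\cM)$.

We regard a homomorphism $\cA\to\cB$ as the 1-arrow ${}_\cB L^2(\cB)_\cA$ in the 2-$C^*$-category of Connes' bimodules, and we write composition by juxtaposition. An expectation $E$ with finite index gives a solution $r,\bar r$ of the conjugate equations for the inclusion, with $r^*r=1$ and $\bar r^*\bar r=\Ind(E)$. For an irreducible finite-index subfactor $N\subset M$, the \textbf{standard invariant} is the rigid 2-$C^*$-category $\cC_{N\subset M}$ generated by the inclusion 1-arrow $X:N\to M$, together with $X$ itself.

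\begin{definition}
A \textbf{representation} of the standard invariant of $N\subset M$ is an inclusion $\cN\subset\cM$, together with a unitary 2-functor from $\cC_{N\subset M}$ to bimodules which sends $X$ to the inclusion 1-arrow of $\cN\subset\cM$.
\end{definition}

The functor need not be full, and nothing is assumed on the centers. Solutions of the conjugate equations are sent to solutions, so $[\cM:\cN]_0\leq[M:N]$.

\begin{definition}
A projection $f\in\cA'\cap\cB$ is \textbf{trivial} if $f\cB f=\cA f$. The inclusion $\cA\subset\cB$ is \textbf{locally trivial} if every non-zero projection in $\cA'\cap\cB$ dominates a non-zero trivial one.
\end{definition}

The sub-1-arrow associated with a trivial projection is a Morita equivalence between central summands of $\cA$ and $\cB$. We call it a \emph{partial equivalence}.

\begin{example}\label{ex:graphs}
Inclusions of atomic algebras are locally trivial, and their matrix dimension is the inclusion graph. Up to amplification, atomic representations are the module categories of $\cC_{N\subset M}$, or the embeddings of its planar algebra into graph planar algebras, see \cite{GMPPS23}. The principal graph always occurs, in the standard representation \cite{Pop94}. If $N\subset M$ is constructed from a finite-dimensional Markov commuting square, the vertical graph occurs by Ocneanu's compactness theorem, and its squared norm is $[M:N]$.

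Finite-index inclusions of type I algebras with arbitrary centers are locally trivial too (Lemma \ref{lem:colour}). So are the diagonal subfactors $\{\mathrm{diag}(g_1(x),\dots,g_n(x))\}\subset M_n(R)$, where the $g_i$ are automorphisms of $R$.
\end{example}

\begin{theorem}\label{thm:main}
For every odd prime $k$ there is an irreducible inclusion $N_k\subset M_k$ of hyperfinite $\II_1$ factors with
$$[M_k:N_k]=2k^2$$
such that every locally trivial representation $\cN\subset\cM$ of its standard invariant satisfies
$$[\cM:\cN]_0=8(k-1).$$
The latter number is the squared norm of the principal graph.
\end{theorem}

\begin{corollary}\label{cor:graphs}
The inclusion graph of every atomic representation of the standard invariant of $N_k\subset M_k$ has squared norm $8(k-1)$. In particular, this invariant does not embed into the standard invariant of an amenable subfactor of index $2k^2$, nor of one constructed from a finite-dimensional Markov commuting square.
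\end{corollary}

In a general inductive limit the standard invariant need not be represented at any finite stage. This case is covered by the following result.

\begin{theorem}\label{thm:approx}
Let $N\subset M$ be any $\II_1$ subfactor with the same standard invariant as $N_k\subset M_k$. There is no sequence of von Neumann subalgebras $B_n\subset M$ such that
\begin{itemize}
\item[$(a)$] $A_n:=E_N(B_n)$ is contained in $B_n$,
\item[$(b)$] $\|x-E_{B_n}(x)\|_2\to0$ for every $x\in M$,
\item[$(c)$] $A_n\subset B_n$ is locally trivial.
\end{itemize}
In particular, no sequence of finite-dimensional subalgebras fulfills $(a)$ and $(b)$.
\end{theorem}

\begin{remark}
Condition $(a)$ is the commuting square condition. The squares are not assumed to be non-degenerate, and the sequence need not be increasing.
\end{remark}

\section{Locally trivial inclusions}\label{sec:lt}

A projection in $\cA'\cap\cB$ has a support in $\cZ(\cA)$ and a support in $\cZ(\cB)$. We say that $\cA\subset\cB$ has \emph{valence at most} $d$ if, for any $d+1$ mutually orthogonal projections in $\cA'\cap\cB$, the product of their supports in $\cZ(\cA)$ is zero, and so is the product of their supports in $\cZ(\cB)$.

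\begin{lemma}\label{lem:valence}
A finite-index inclusion has bounded valence. If $\cB$ has a normal faithful tracial state, and the trace-preserving expectation onto $\cA$ fulfills $E(x)\geq d^{-1}x$ for all $x\geq0$, where $d$ is an integer, then the valence is at most $d$.
\end{lemma}

\begin{proof}
Let $f\in\cA'\cap\cB$ be a projection. As $E(f)$ is central in $\cA$, an inequality $E(f)\geq d^{-1}f$ implies that $E(f)$ dominates $d^{-1}$ times the support of $f$ in $\cZ(\cA)$. Summing over orthogonal projections gives the bound on the side of $\cA$. In the finite-index case, the Pimsner--Popa inequality \cite{PiPo86}, \cite[Lem.~2.7]{LoRo97} holds for $E$ and for the dual expectation, which takes care of both sides.

In the tracial case, let $f_1,\dots,f_s$ be orthogonal, with a non-zero product of supports in $\cZ(\cB)$. By comparison theory there are non-zero partial isometries $v_i\in\cB$ with a common initial projection and $v_iv_i^*\leq f_i$. Then $x=s^{-1}\sum_{i,j}v_iv_j^*$ is a projection. The trace property gives $E(f_i\cB f_j)=0$ for $i\neq j$. Hence $d^{-1}x\leq E(x)\leq s^{-1}$, and $s\leq d$.
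\end{proof}

\begin{lemma}\label{lem:colour}
Let $\cA\subset\cB$ have valence at most $d$.
\begin{itemize}
\item[$(a)$] If it is locally trivial, every projection in $\cA'\cap\cB$ is a sum of $2d$ trivial projections, some of which may be zero.
\item[$(b)$] If $\cA$ is of type I, it is locally trivial.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ Given $f$, choose a maximal family of non-zero trivial subprojections whose supports are pairwise orthogonal in both centers. Their sum $f_1$ is trivial. If $a_1\in\cZ(\cA)$ and $b_1\in\cZ(\cB)$ are its supports, maximality gives $f\leq a_1\vee b_1$. Repeat this with $f-f_1$, and so on. After $2d$ steps the remainder $g$ lies under $a_i\vee b_i$ for every $i$. If $g\neq0$, we can choose $c_i\in\{a_i,b_i\}$ with $g\prod_i c_i\neq0$. At least $d$ of the choices are on the same side, and the corresponding $f_i$ together with $g$ violate the bound on the valence.

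$(b)$ Let $f\neq0$, and let $\mathcal{D}$ be a maximal abelian subalgebra of $\cA'\cap\cB$ containing $f$. Choose as many orthogonal projections $e_i\leq f$ in $\mathcal{D}$ as possible such that the product $c$ of their supports in $\cZ(\cA)$ is non-zero, and set $e=e_1c$. For any projection $e'\leq e$ in $\mathcal{D}$, the supports of $e'$ and $e-e'$ in $\cZ(\cA)$ are orthogonal by maximality. Thus $\mathcal{D}e=\cZ(\cA)e$. Repeating the argument under $e$ on the side of $\cB$, we may assume in addition that $\mathcal{D}e=\cZ(\cB)e$.

Now $\cA e\subset e\cB e$ have a common center $Z$, which is maximal abelian in the relative commutant, hence equal to it. Let $p$ be an abelian projection of $\cA e$ with full central support. Then $p\cB p=(p\cA p)'\cap p\cB p=Zp=p\cA p$, so $e$ is trivial.
\end{proof}

\begin{lemma}\label{lem:three}
Let $\cB=\cA\rtimes_\theta\ZZ/p$ with $p$ prime. There is a partition $1=z_{\rm in}+z_{\rm fr}+z_{\rm out}$ by projections in $\cZ(\cA)\cap\cZ(\cB)$ such that
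\begin{itemize}
\item[$(a)$] $\theta$ is inner on $\cA z_{\rm in}$, and the dual action is inner on $\cB z_{\rm fr}$,
\item[$(b)$] $z_{\rm in}$ and $z_{\rm fr}$ are sums of $p$ trivial projections,
\item[$(c)$] $(\cA'\cap\cB)z_{\rm out}=\cZ(\cA)z_{\rm out}=\cZ(\cB)z_{\rm out}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u\in\cB$ be the unitary implementing $\theta$. Let $1-z_{\rm fr}$ be the largest central projection under which $\theta$ fixes $\cZ(\cA)$ pointwise, and $z_{\rm in}\leq1-z_{\rm fr}$ the largest one on which $\theta$ is inner.

As $p$ is prime, the translates of a non-invariant central projection generate a finite Boolean algebra in which some atom has a free orbit. By maximality, $z_{\rm fr}=\sum_j\theta^j(c)$ for a projection $c\in\cZ(\cA)$. Each $\theta^j(c)$ is trivial, and $\sum_je^{2\pi ij/p}\theta^j(c)$ implements a generator of the dual action on $\cB z_{\rm fr}$.

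If $\theta=\Ad t$ on $\cA z_{\rm in}$, then $t^*u$ is central in $\cB z_{\rm in}$ and its $p$-th power lies in $\cZ(\cA)$. Dividing by a $p$-th root of this power we find $\cB z_{\rm in}=\cA z_{\rm in}\otimes\mathbb{C}^p$.

On $z_{\rm out}$ no $\theta^j$ with $0<j<p$ has an inner part, since $\theta$ is a power of $\theta^j$. If $\sum_ja_ju^j\in\cB z_{\rm out}$ commutes with $\cA$, then $xa_j=a_j\theta^j(x)$ for all $x\in\cA$, so $a_j=0$ for $j\neq0$ by polar decomposition. Since $\theta$ fixes $\cZ(\cA)z_{\rm out}$, we obtain $(c)$.
\end{proof}

\section{Obstructed towers}\label{sec:tower}

We call an automorphism $g$ \emph{anomalous} if there is a unitary $w$ with
\begin{equation}\label{eq:anomalous}
g^2=\Ad w,\qquad g(w)=-w.
\end{equation}
For factors this says that $g$ has outer period 2 and obstruction $-1$ in the sense of Connes \cite{Con77}. The property depends only on the outer class of $g$: for $\Ad t\circ g$, use $tg(t)w$.

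\begin{lemma}\label{lem:anomaly}
An anomalous automorphism is not inner on any non-zero central summand.
\end{lemma}

\begin{proof}
If $g=\Ad t$ on the summand given by $c$, then $wc$ is $t^2$ times a central element. Hence it is fixed by $g$, and $c=0$ by (\ref{eq:anomalous}).
\end{proof}

\begin{definition}\label{def:tower}
An \textbf{obstructed tower} is a chain $\cN\subset\cP\subset\cQ\subset\cM$ of von Neumann algebras of the form
$$\cP=\cN\rtimes\ZZ/k,\qquad\cQ=\cP\rtimes_\alpha\ZZ/2,\qquad\cM=\cQ\rtimes_\kappa\ZZ/k,$$
with the following property. Let $h$ be a generator of the dual action on $\cP$, and $\beta$ the generator of the dual action on $\cQ$. Then, for $0<j<k$, the automorphisms
$$\alpha h^j\alpha h^{-j}\ \text{ of }\cP\qquad\text{and}\qquad\beta\kappa^j\beta\kappa^{-j}\ \text{ of }\cQ$$
are anomalous.
\end{definition}

Let $u_1,u_2,u_3$ be the unitaries implementing the three actions, and let $E:\cM\to\cN$ be the product of the three canonical expectations. The $2k^2$ unitaries $m=u_3^{j_3}u_2^{j_2}u_1^{j_1}$ form a basis for $E$. The dual expectation is
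$$E'(x)=\frac1{2k^2}\sum_m mxm^*,\qquad x\in\cN'\cap\cM.$$

\begin{proposition}\label{prop:z}
Let $\cN\subset\cP\subset\cQ\subset\cM$ be an obstructed tower, and assume that $\cN\subset\cM$ is locally trivial. Then there is a projection $z\in\cZ(\cP)\cap\cZ(\cQ)$ such that
\begin{equation}\label{eq:z}
E(z)\leq\frac1k,\qquad E'(1-z)\leq\frac1k.
\end{equation}
Moreover, $[\cM:\cN]_0\leq8(k-1)$.
\end{proposition}

\begin{remark}
By (\ref{eq:z}), no state on $\cN'\cap\cM$ is invariant under both $E$ and $E'$. In the terminology of \cite{GiLo19}, $E$ has no spherical state.
\end{remark}

\begin{proof} (of Proposition \ref{prop:z}).
Apply Lemma \ref{lem:three} to $\cP\subset\cQ$. We first show that $z_{\rm out}=0$. This needs an argument, because local triviality does not pass to intermediate inclusions in general.

By Lemma \ref{lem:three}, the 1-arrow of each of the three steps is a finite sum of partial equivalences and of one outer summand. For each of these summands $Y$, the centers of the source and of the target both map onto $\End(Y)$. Moreover $Y$ has a solution of the conjugate equations for which $r^*r$ and $\bar r^*\bar r$ are $d_Y$ times the respective supports. Here $d_Y=1$ for a partial equivalence, and $d_Y=\sqrt p$ for the outer summand of a step of order $p$.

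Assume that the outer summand $Y_2$ of the middle step is non-zero. Choose summands $Y_1$ and $Y_3$ of the first and of the last step such that $Y=Y_3Y_2Y_1\neq0$. Cut each of the four algebras by the support of the action of its center on $Y$. Then the $Y_i$ identify the four centers with a single abelian algebra $Z$. In the 2-$C^*$-category generated by the $Y_i$ and their conjugates, $Z$ acts in the same way on the two sides of every 1-arrow, so both compositions of 2-arrows are $Z$-bilinear.

Fix a character $\chi$ of $Z$, and divide every space of 2-arrows by its closed submodule generated by $\ker\chi$. The result is a rigid 2-$C^*$-category with simple units, in which $Y_i$ is simple and has dimension $d_{Y_i}$. By multiplicativity of the dimension \cite{LoRo97}, the square of the dimension of $Y$ is $2$, $2k$ or $2k^2$. On the other hand, $Y$ is a sub-1-arrow of $\cN\subset\cM$, hence a finite sum of partial equivalences by Lemma \ref{lem:valence} and \ref{lem:colour}. In the quotient each of them becomes zero or invertible, so the dimension of $Y$ is an integer by additivity. As $k$ is odd, this is a contradiction.

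Now set $z=z_{\rm in}$, so that $\alpha$ is inner on $\cP z$ and $\beta$ is inner on $\cQ(1-z)$. For $0<j<k$, both $\alpha$ and $h^j\alpha h^{-j}$ are inner under $zh^j(z)$, hence so is their product. By Lemma \ref{lem:anomaly}, the projections $h^j(z)$, $j\in\ZZ/k$, are mutually orthogonal. The same holds for the projections $\kappa^j(1-z)$. Since $z$ commutes with $u_1$ and $u_2$,
$$E(z)=\frac1k\sum_jh^j(z)\leq\frac1k,\qquad E'(1-z)=\frac1k\sum_j\kappa^j(1-z)\leq\frac1k.$$

Finally, let $w=(k-1)z+(1-z)$. By (\ref{eq:z}),
$$E(w)\leq1+\frac{k-2}{k}=\frac{2(k-1)}k,\qquad E'(w^{-1})\leq\frac1{k-1}\Big(1+\frac{k-2}k\Big)=\frac2k.$$
The expectation $E_w(x)=E(w)^{-1}E(w^{1/2}xw^{1/2})$ has the basis $mw^{-1/2}E(w)^{1/2}$. Therefore
$$\Ind(E_w)=2k^2E'\big(w^{-1}E(w)\big)\leq2k^2\cdot\frac{2(k-1)}k\cdot\frac2k=8(k-1).\qedhere$$
\end{proof}

\begin{remark}
For $k\geq5$ the centers in Proposition \ref{prop:z} must be infinite-dimensional. Otherwise, let $a=\dim\cZ(\cP)z$ and $b=\dim\cZ(\cQ)(1-z)$. The proofs above give $a+2b=\dim\cZ(\cP)\geq ka$ and $2a+b=\dim\cZ(\cQ)\geq kb$, hence $k\leq3$.
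\end{remark}

The relations in Definition \ref{def:tower} belong to the standard invariant, in the following sense.

\begin{lemma}\label{lem:transfer}
Let $N\subset P\subset Q\subset M$ be an obstructed tower of $\II_1$ factors with $N'\cap M=\mathbb{C}$, and let $\cN\subset\cM$ be a representation of the standard invariant of $N\subset M$. After tensoring with $B(\ell^2)$, the inclusion $\cN\subset\cM$ is refined by an obstructed tower. No tensoring is needed if $\cN\subset\cM$ is a $\II_1$ subfactor with the same standard invariant as $N\subset M$.
\end{lemma}

\begin{proof}
We use the realization of Q-systems \cite{BKLR15}, \cite{CHPJP22}: Q-systems in the bimodules over a von Neumann algebra are realized by finite-index extensions, and bimodules over Q-systems by bimodules over these extensions, compatibly with tensor products and 2-arrows.

The factors $P,Q,M$ are nested Q-systems in $\cC_{N\subset M}$. They are graded by $\ZZ/k$, $\ZZ/2$, $\ZZ/k$, and in each case the part of degree zero is the previous algebra. The parts of degree one are invertible bimodules over it, the last two being $\alpha$ and $\kappa$. The automorphisms $h$ and $\beta$ are the grading automorphisms of $P$ and $Q$. These bimodules and their relative tensor products all lie in $\cC_{N\subset M}$ as $N$-$N$ bimodules. Relation (\ref{eq:anomalous}) says that a unitary 2-arrow $w$ between $1$ and $g^2$ fulfills $1_g\otimes w=-w\otimes1_g$.

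Applying the 2-functor and then the realization, we obtain algebras $\cN\subset\cP\subset\cQ\subset\cM$ with the same gradings and relations. An invertible bimodule over a properly infinite $\sigma$-finite algebra is given by an automorphism, and so is one of finite order over a $\II_1$ factor. In either case each part of degree one contains a unitary $u$. Dividing $u$ by a $p$-th root of $u^p$ taken in $W^*(u^p)$, we get $u^p=1$, where $p$ is the order of the grading. Hence each step is a crossed product whose dual action is the grading.
\end{proof}

\section{A hyperfinite tower from noncommutative tori}\label{sec:tori}

A \emph{$G$-kernel} on $R$ is an injective homomorphism $G\to\Out(R)$. It has an obstruction in $H^3(G,\TT)$. We use Ocneanu's theorem \cite{Ocn85}: if $G$ is countable and amenable, two $G$-kernels on $R$ with the same obstruction are conjugate by an automorphism of $R$.

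If $g\in G$ has order $n$, lift it to an automorphism and write $g^n=\Ad w$. The restriction of the obstruction to $\langle g\rangle$ is determined by Connes' invariant, the scalar $g(w)w^*$ \cite{Con77}. For the groups that we need, these scalars determine the whole obstruction.

\begin{lemma}\label{lem:detect}
Let $C=\ZZ[1/2]/\ZZ$ and $G=C^s$ with $s$ finite. A class in $H^3(G,\TT)$ which vanishes on every finite cyclic subgroup is zero.
\end{lemma}

\begin{proof}
Since $H^3(G,\TT)=\Hom(H_3(G),\TT)$, we have to show that $H_3(G)$ is generated by classes coming from finite cyclic subgroups. For $s=1$ this holds because homology commutes with direct limits.

Let $A,B$ be abelian groups with $H_2(A)=H_2(B)=0$. This covers finite cyclic groups and, as $H_2=\Lambda^2$, divisible torsion groups. The K\"unneth formula gives a natural exact sequence
$$0\to H_3(A)\oplus H_3(B)\to H_3(A\times B)\to\Tor(A,B)\to0.$$
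Take $A=C^{s-1}$ and $B=C$. The group $\Tor(A,B)$ is generated by the images of $\Tor(\ZZ/n,\ZZ/n)$ under pairs of embeddings of $\ZZ/n$ into $A$ and $B$. By induction on $s$, it remains to treat the group $(\ZZ/n)^2$. Its cohomology $H^3(\,\cdot\,,\TT)=H^4(\,\cdot\,,\ZZ)$ consists of the classes $ax^2+bxy+cy^2$ with $a,b,c\in\ZZ/n$. The restrictions to the two axes and to the diagonal are $a$, $c$ and $a+b+c$, and these determine the class.
\end{proof}

Write $\ee(t)=e^{2\pi it}$. Given irrational numbers $\theta=(\theta_j)_{j\in\ZZ/k}$, let $R_\theta$ be the tensor product of the $k$ irrational rotation factors generated by unitaries with $u_jv_j=\ee(\theta_j)v_ju_j$. It is isomorphic to $R$. (In this section $u_j$ always denotes these generators.)

Let $V=\ZZ^{2k}$, with basis $e_j,f_j$ and the standard scalar product. The ordered monomials $w_b$, $b\in V$, with $w_{e_j}=u_j$ and $w_{f_j}=v_j$, form an orthonormal basis of $L^2(R_\theta)$. For $s\in\mathbb{R}^{2k}$ let $T_s$ be the automorphism $w_b\mapsto\ee(s\cdot b)w_b$. Then
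$$\Ad w_b=T_{\Theta b},\qquad\text{where}\quad\Theta e_j=\theta_jf_j,\quad\Theta f_j=-\theta_je_j.$$
If $T_s=\Ad w$, comparison of Fourier coefficients shows that $T_s=\Ad w_b$ for any $b$ in the support of $w$. Hence $T_s$ is inner exactly when $s\in V+\Theta V$.

Let $L=V\oplus V$, with the quadratic form $q(a,b)=a\cdot b$. For $x=(a,b)\in L[1/2]=L\otimes\ZZ[1/2]$ set
$$\gamma^\theta_x=T_{a+\Theta b}.$$
The $\theta_j$ are irrational, so $\gamma^\theta_x$ is inner only for $x\in L$. We obtain a kernel of the locally finite group $G=L[1/2]/L$. Let $\lambda=(a,b)\in L$, and assume that $x=\lambda/n$ has order $n$ in $G$. Then $(\gamma^\theta_x)^n=\Ad w_b$ and, as $\Theta$ is skew-symmetric,
\begin{equation}\label{eq:obs}
\gamma^\theta_x(w_b)=\ee\big(q(\lambda)/n\big)\,w_b.
\end{equation}
This scalar does not depend on $\theta$. Lemma \ref{lem:detect} and Ocneanu's theorem now give the following, where $\equiv$ denotes equality modulo inner automorphisms.

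\begin{lemma}\label{lem:iso}
For any $\theta,\theta'$ and any automorphism $\sigma$ of $L$ preserving $q$, there is an isomorphism $\phi:R_\theta\to R_{\theta'}$ such that $\phi\gamma^\theta_x\phi^{-1}\equiv\gamma^{\theta'}_{\sigma x}$ for all $x\in L[1/2]$.
\end{lemma}

\begin{proposition}\label{prop:exist}
There is an obstructed tower $N\subset P\subset Q\subset M$ of hyperfinite $\II_1$ factors, together with locally finite subgroups $G_P\subset\Out(P)$ and $G_Q\subset\Out(Q)$, such that
\begin{itemize}
\item[$(a)$] $G_P$ contains $\alpha$ and is normalized by $h$, while $G_Q$ contains $\beta$ and is normalized by $\kappa$,
\item[$(b)$] if $\iota:P\to Q$ is the inclusion, the 1-arrows $\iota g$, $g\in G_P$, are the same up to equivalence as the 1-arrows $g'\iota$, $g'\in G_Q$.
\end{itemize}
The subfactor $N\subset M$ is irreducible and has index $2k^2$.
\end{proposition}

\begin{proof}
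Let all the $\theta_j$ be equal to one irrational number $\vartheta$, and set $Q=R_\theta$. Let $P$ be the subfactor obtained by replacing the generator $u_0$ with $u_0^2$. Thus $P=R_{\theta'}$, where $\theta'_0=2\vartheta$ and $\theta'_j=\vartheta$ for $j\neq0$. Dividing $u_0$ by a square root of $u_0^2$ in $P$, we see that $Q=P\rtimes_\alpha\ZZ/2$ with
$$\alpha\equiv\Ad u_0|_P=\gamma^{\theta'}_{(0,e_0)/2},\qquad\beta=\gamma^\theta_{(e_0,0)/2}.$$
Let $G_P$ and $G_Q$ be the images of the kernels $\gamma^{\theta'}$ and $\gamma^\theta$. Both consist of the classes of the $T_s$ with all coordinates of $s$ in $\ZZ[1/2]+\vartheta\ZZ[1/2]$. Restriction from $Q$ to $P$ doubles one coordinate of $s$, and this proves $(b)$.

Let $\pi$ be the cyclic shift of the $k$ tensor factors of $R_\theta$, and let $S$ be the corresponding shift of $V$ and of $L$. Then $\pi\gamma^\theta_x\pi^{-1}=\gamma^\theta_{Sx}$. Set
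$$b=e_1+\dots+e_{(k-1)/2},\qquad\lambda=(e_0,b)\in L.$$
For $j\neq0$ in $\ZZ/k$, exactly one of $j$ and $-j$ lies in $\{1,\dots,(k-1)/2\}$. Therefore
$$q(\lambda+S^j\lambda)=e_0\cdot S^jb+e_j\cdot b=1.$$
In particular $(\lambda+S^j\lambda)/2$ has order 2 in $G$, and by (\ref{eq:obs})
\begin{equation}\label{eq:model}
\gamma^\theta_{\lambda/2}\,\pi^j\,\gamma^\theta_{\lambda/2}\,\pi^{-j}\quad\text{is anomalous for }0<j<k.
\end{equation}

The integer matrix $B=be_0^t-e_0b^t$ is skew-symmetric and $Be_0=b$. So $\sigma_Q(a,c)=(a,c-Ba)$ and $\sigma_P(a,c)=(c-Ba,a)$ are automorphisms of $L$ preserving $q$, with
$$\sigma_Q\lambda=(e_0,0),\qquad\sigma_P\lambda=(0,e_0).$$
Let $\phi_Q:R_\theta\to Q$ and $\phi_P:R_\theta\to P$ be the isomorphisms given by Lemma \ref{lem:iso}. They carry the class of $\gamma^\theta_{\lambda/2}$ to the classes of $\beta$ and of $\alpha$ respectively. Define
$$\kappa=\phi_Q\pi\phi_Q^{-1},\qquad h=\phi_P\pi\phi_P^{-1},\qquad N=P^h,\qquad M=Q\rtimes_\kappa\ZZ/k.$$
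Then $(a)$ holds. The automorphisms $h$ and $\kappa$ generate outer actions of $\ZZ/k$, so $P$ is the crossed product of $N$ by $\ZZ/k$, with dual action $h$. By (\ref{eq:model}) the tower is obstructed. All four factors are hyperfinite and $[M:N]=2k^2$.

Let $\iota_1:N\to P$ and $\iota_3:Q\to M$ be the inclusions. We have
\begin{equation}\label{eq:fusion}
\iota_1\bar\iota_1\cong\bigoplus_jh^j,\qquad\bar\iota\iota\cong1\oplus\alpha,\qquad\iota\bar\iota\cong1\oplus\beta,\qquad\bar\iota_3\iota_3\cong\bigoplus_i\kappa^i.
\end{equation}
By Frobenius reciprocity, $\dim N'\cap M=\sum_{i,j}\dim\Hom(\kappa^i\iota h^j,\iota)$. If $\kappa^i\iota h^j\cong\iota$, then (\ref{eq:fusion}) gives $\kappa^i\beta\kappa^{-i}\equiv\beta$ and $h^{-j}\alpha h^j\equiv\alpha$. Anomalous automorphisms are outer, so $i=j=0$. Thus $N'\cap M=\mathbb{C}$.
\end{proof}

We denote this subfactor by $N_k\subset M_k$.

\begin{remark}
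Both $N\subset Q$ and $P\subset M$ have finite depth, because $\alpha,h$ generate a finite subgroup of $\Out(P)$, and $\beta,\kappa$ a finite subgroup of $\Out(Q)$. So each of them is a limit of multi-matrix inclusions \cite{Pop94}. By Theorem \ref{thm:approx}, the two approximations cannot be made compatible.
\end{remark}

\section{The principal graph and the lower bound}\label{sec:graph}

Let $X=\iota_3\iota\iota_1$ be the inclusion 1-arrow of $N_k\subset M_k$, and let $\Gamma$ be its principal graph. The numbers
$$m_n=\dim\Hom\big(1,(\bar XX)^n\big)$$
count the closed walks of length $2n$ at the root of $\Gamma$. Hence $m_n\leq\|\Gamma\|^{2n}$ and $m_n^{1/n}\to\|\Gamma\|^2$.

\begin{proposition}\label{prop:lower}
We have $\|\Gamma\|^2\geq8(k-1)$.
\end{proposition}

\begin{proof}
Let $H=\langle h\rangle$ and $K=\langle\kappa\rangle$. By (\ref{eq:fusion}) and Frobenius reciprocity, $m_n=\dim\Hom(1,W^n)$, where $W=\bigoplus_{i,j}\bar\iota\kappa^i\iota h^j$. So $W^n$ is the direct sum of the 1-arrows
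\begin{equation}\label{eq:word}
h_0\,\bar\iota\kappa_1\iota\,h_1\,\bar\iota\kappa_2\iota\,h_2\cdots\bar\iota\kappa_n\iota\,h_n,\qquad h_i\in H,\ \kappa_i\in K,
\end{equation}
with $h_0=1$. We claim that, for arbitrary $h_0$, if $h_0\kappa_1h_1\cdots\kappa_nh_n=1$ in the free product $H*K$, then (\ref{eq:word}) is a direct sum of $2^n$ elements of $G_P$.

This is clear for $n=0$. For $n\geq1$, one of the letters $\kappa_1,h_1,\dots,h_{n-1},\kappa_n$ is trivial by the normal form theorem. Then (\ref{eq:word}) contains a factor $\bar\iota\iota\cong1\oplus\alpha$ or $\iota\bar\iota\cong1\oplus\beta$. By Proposition \ref{prop:exist}, an element of $G_P$ or $G_Q$ can be moved to the left past any of the factors $h_i,\kappa_i,\iota,\bar\iota$, and it remains an element of one of these groups. Thus (\ref{eq:word}) is a sum of two elements of $G_P$, multiplied by a word of the same kind with $n-1$ in place of $n$. The claim follows by induction.

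Let $s_n$ be the number of solutions of $\kappa_1h_1\cdots\kappa_nh_n=1$ in $H*K$. By the claim, $W^n$ contains a direct sum of $2^ns_n$ elements of $G_P$. These generate a finite group, say of order $o$. For every $l$, some element of this group occurs in $W^{nl}$ at least $(2^ns_n)^l/o$ times. Taking $o$-th powers,
$$\|\Gamma\|^{2nlo}\geq m_{nlo}\geq\big((2^ns_n)^l/o\big)^o.$$
As $l\to\infty$ we get $\|\Gamma\|^{2n}\geq2^ns_n$.

Now $ks_n$ is the number of closed walks of length $2n$ at a vertex of the Bass--Serre tree of $H*K$. This tree is $k$-regular, so its norm is $2\sqrt{k-1}$ \cite{Kes59}. Hence $s_n^{1/n}\to4(k-1)$, and the statement follows.
\end{proof}

\begin{lemma}\label{lem:lower}
Every representation $\cN\subset\cM$ of the standard invariant of $N_k\subset M_k$ fulfills $[\cM:\cN]_0\geq\|\Gamma\|^2$.
\end{lemma}

\begin{proof}
Take an expectation with finite index, and let $c$ be the norm of its index. Let $Y$ be the image of $(\bar XX)^n$. Composing the associated solutions of the conjugate equations, we obtain a solution $r,\bar r$ for $Y$ with $\|r\|\|\bar r\|\leq c^n$. The representation provides $m_n$ isometries $v_i:1\to Y$ with orthogonal ranges. Set
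$$a_i=(1_{\bar Y}\otimes v_i^*)\,r,\qquad b_i=(v_i^*\otimes1_{\bar Y})\,\bar r.$$
The conjugate equations give $b_i^*a_i=v_i^*v_i=1$. Moreover $\sum_ia_i^*a_i\leq r^*r$ and $\sum_ib_i^*b_i\leq\bar r^*\bar r$. By the Cauchy--Schwarz inequality, $m_n\leq\|r\|\|\bar r\|\leq c^n$ for every $n$.
\end{proof}

\begin{proof} (of Theorem \ref{thm:main}).
Let $\cN\subset\cM$ be a locally trivial representation. Tensoring with $B(\ell^2)$ changes neither local triviality nor the minimal index. By Lemma \ref{lem:transfer} and Proposition \ref{prop:z}, together with the last two results,
$$8(k-1)\leq\|\Gamma\|^2\leq[\cM:\cN]_0\leq8(k-1).$$
Locally trivial representations exist by Example \ref{ex:graphs}, so $\|\Gamma\|^2=8(k-1)$ as well.
\end{proof}

\begin{proof} (of Corollary \ref{cor:graphs}).
Let $\Lambda$ be the inclusion graph of an atomic representation $\cN\subset\cM$. Cut the inclusion 1-arrow by finite sums of minimal central projections of the two algebras. This does not increase the minimal index. By \cite{GiLo19}, the minimal index of the cut-down is the squared norm of the corresponding finite submatrix of $\Lambda$. Hence $\|\Lambda\|^2\leq[\cM:\cN]_0=8(k-1)$.

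The inclusion matrix of the image of $(\bar XX)^n$ is $(\Lambda^t\Lambda)^n$, and its diagonal entries are at least $m_n$. Hence $\|\Lambda\|^2\geq\|\Gamma\|^2=8(k-1)$.

An embedding as in the second statement would give, by Example \ref{ex:graphs}, an atomic representation with $\|\Lambda\|^2=2k^2>8(k-1)$.
\end{proof}

\section{Approximation by commuting squares}\label{sec:approx}

We conclude by applying Proposition \ref{prop:z} to an ultraproduct. Its centers are in general diffuse, even if the approximating algebras are finite-dimensional.

\begin{proof} (of Theorem \ref{thm:approx}).
By Lemma \ref{lem:transfer}, $N\subset M$ is refined by an obstructed tower $N\subset P\subset Q\subset M$ of $\II_1$ factors, with implementing unitaries $u_1,u_2,u_3$. Assume that $(B_n)$ fulfills $(a)$, $(b)$ and $(c)$. Inside a tracial ultrapower $M^\omega$, set
$$\cM=\prod\nolimits_\omega B_n,\qquad\cQ=\cM\cap Q^\omega,\qquad\cP=\cM\cap P^\omega,\qquad\cN=\cM\cap N^\omega.$$
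By $(b)$ we have $M\subset\cM$. By $(a)$ we have $E_{N^\omega}(\cM)=\cN=\prod_\omega A_n$.

First we check that these algebras form an obstructed tower. The expectation onto $P^\omega$ is $x\mapsto\sum_jE_{N^\omega}(xu_1^{-j})u_1^j$, so it preserves $\cM$. In the same way, using $u_2$, the expectation onto $Q^\omega$ preserves $\cM$. Hence
$$\cP=\bigoplus_j\cN u_1^j,\qquad\cQ=\cP\oplus\cP u_2,\qquad\cM=\bigoplus_j\cQ u_3^j,$$
and each $u_i$ normalizes the smaller algebra of its step. These are crossed products, and their four automorphisms are the restrictions of the ultrapowers of $h,\alpha,\beta,\kappa$. The relations (\ref{eq:anomalous}) persist, with the same unitaries $w\in P$ and $w\in Q$.

Next we check that $\cN\subset\cM$ is locally trivial. For $x\in B_n$,
$$\|x-E_{A_n'\cap B_n}(x)\|_2\leq\sup_u\|[x,u]\|_2,$$
where $u$ runs over the unitaries of $A_n$. Therefore $\cN'\cap\cM=\prod_\omega(A_n'\cap B_n)$, and every projection $f\in\cN'\cap\cM$ lifts to projections $f_n\in A_n'\cap B_n$. By $(a)$, the trace-preserving expectation of $B_n$ onto $A_n$ is the restriction of $E_N$. So it fulfills the Pimsner--Popa inequality with $d=2k^2$, independently of $n$. By $(c)$ and Lemma \ref{lem:valence} and \ref{lem:colour}, each $f_n$ is a sum of $2d$ trivial projections $f_{n,i}$. A contraction in $A_nf_{n,i}$ lifts to a contraction in $A_n$, so the projections $(f_{n,i})_n$ are trivial for $\cN\subset\cM$. Their sum is $f$.

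Proposition \ref{prop:z} now gives a projection $z$ with $E(z)\leq1/k$ and $E'(1-z)\leq1/k$. Both $E$ and $E'$ preserve the trace $\tau$ of $M^\omega$. Thus
$$1=\tau(z)+\tau(1-z)\leq\frac2k,$$
which is impossible for $k\geq3$.
\end{proof}

\end{document}
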